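\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\X}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title[Sharp bounds for parametrized arrangements]{Sharp bounds on the number of topological types in a parametrized family of arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T\subset\R^{k_1+k_2+\ell}$ be definable in an o-minimal structure over $\R$. Any $n$ fibers of $T$ over $\R^\ell$ give a family of arrangements $\A_z$ in $\R^{k_1}$, parametrized by $z\in\R^{k_2}$. For closed $T$ we prove that the $\A_z$ have at most $C(T)\cdot n^{(k_1+1)k_2}$ homotopy types, improving Basu's exponent $(k_1+3)k_2$. For arbitrary $T$ we prove that they have at most $C(T)\cdot n^{g(k_1+1)k_2}$ homeomorphism types, where $g(m)\approx 3^{m/3}$ is the largest product of positive integers with sum $m$. Both exponents are attained by compact semi-algebraic families, for all $k_1$ and $k_2$. In particular, the singly exponential bounds on homeomorphism types conjectured by Basu and by Basu and Vorobjov are false. The same examples show that semi-algebraic sets need not have triangulations of singly exponential size. The main technical tool is a Whitney stratification of an arrangement whose strata of codimension $c$ depend locally on only $g(c)$ of the objects.
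\end{abstract}
\maketitle

\section{Introduction}

Suppose that the $n$ objects of an arrangement in $\R^{k_1}$ move with a parameter $z\in\R^{k_2}$. If they are drawn from a tame family, only finitely many topological types appear, and one can ask how their number grows with $n$. For moving hyperplanes the type changes when $k_1+1$ of them become dependent. This gives about $n^{k_1+1}$ hypersurfaces in the parameter space, and about $n^{(k_1+1)k_2}$ types. Basu \cite{Basu08} proved a bound of this order for stable homotopy types in any o-minimal structure, and a larger one for homotopy types. He conjectured that the number of homeomorphism types is singly exponential as well.

We determine the exact exponent both for homotopy types and for homeomorphism types. The count for hyperplanes is the correct one for homotopy types. For homeomorphism types it is correct precisely when $k_1\le3$, and the true bound is doubly exponential in $k_1$. We begin with the definitions.

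\subsection{Definable Families and Arrangements}
We fix an o-minimal structure over the field $\R$; see \cite{Coste,Dries}. Let $k_1,k_2\ge1$ and let $T\subset\R^{k_1+k_2+\ell}$ be definable. For $y\in\R^\ell$ put
\[
T_y=\{(x,z)\in\R^{k_1+k_2}\mid (x,z,y)\in T\}.
\]
The projection $\R^{k_1+k_2}\to\R^{k_2}$ is denoted by $\pi$, and $[n]=\{1,\dots,n\}$.

\begin{definition}[$T$-arrangement]
A \emph{$T$-arrangement} is an indexed family $\A=\{A_1,\dots,A_n\}$ with $A_i=T_{y_i}$ for some $y_i\in\R^\ell$. For $z\in\R^{k_2}$ we write $\A_z=\{A_{1,z},\dots,A_{n,z}\}$, where $A_{i,z}=\{x\in\R^{k_1}\mid(x,z)\in A_i\}$.
\end{definition}

\subsection{Topological Types}
We use the equivalences of \cite{Basu08}, together with an ambient version.

\begin{definition}[topological type]
Let $\A=\{A_i\}_{i\in[n]}$ and $\B=\{B_i\}_{i\in[n]}$ be arrangements in $\R^k$. A continuous map $\bigcup A_i\to\bigcup B_i$ is \emph{diagram preserving} if it sends each $A_i$ into $B_i$. The arrangements are \emph{homeomorphic} if there are mutually inverse diagram preserving maps between them. They are \emph{homotopy equivalent} if there are diagram preserving maps in both directions whose composites are homotopic to the identities through diagram preserving maps. They are \emph{ambient homeomorphic} if a homeomorphism of $\R^k$ carries each $A_i$ onto $B_i$.
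\end{definition}

Ambient homeomorphic arrangements are homeomorphic, and homeomorphic ones are homotopy equivalent.

\subsection{The Function $g$}
Put $g(0)=1$, and for $m\ge1$ let
\[
g(m)=\max\{r_1\cdots r_h\mid h\ge1,\ r_j\in\mathbb Z_{>0},\ r_1+\dots+r_h=m\}.
\]
The values for $m=1,\dots,8$ are $1,2,3,4,6,9,12,18$, and $3^{\lfloor m/3\rfloor}\le g(m)\le3^{m/3}$. The function $g$ is non-decreasing, and
\begin{equation}\label{eq:g}
r\cdot g(m)\le g(m+r)\qquad(r\ge1,\ m\ge0).
\end{equation}

\subsection{Main Results}

\begin{theorem}\label{the:homotopy}
Let $T$ be closed and definable. There is a constant $C=C(T)$ such that, for every $T$-arrangement $\A$ of $n$ sets, the arrangements $\A_z$, $z\in\R^{k_2}$, have at most
\[
C\cdot n^{(k_1+1)k_2}
\]
homotopy types.
\end{theorem}

\begin{corollary}\label{cor:boolean}
Let $T$ be closed and definable, and let $S$ be a Boolean combination of the $n$ sets of a $T$-arrangement. Then the fibers $S_z$ have at most $C(T)\cdot n^{(k_1+1)k_2}$ homotopy types.
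\end{corollary}

\begin{theorem}\label{the:homeo}
Let $T$ be any definable set. There is a constant $C=C(T)$ such that, for every $T$-arrangement $\A$ of $n$ sets, the arrangements $\A_z$, $z\in\R^{k_2}$, have at most
\[
C\cdot n^{g(k_1+1)k_2}
\]
ambient homeomorphism types.
\end{theorem}

Neither exponent can be lowered.

\begin{theorem}\label{the:lower}
For all $k_1,k_2\ge1$ there are compact semi-algebraic sets $T,T'\subset\R^{k_1+k_2+2}$ and a constant $c>0$ such that, for all large $n$:
\begin{enumerate}
\item for some $T$-arrangement $\A$ of $n$ sets, the $\A_z$ have at least $c\cdot n^{(k_1+1)k_2}$ homotopy types;
\item for some $T'$-arrangement $\A$ of $n$ sets, the $\A_z$ have at least $c\cdot n^{g(k_1+1)k_2}$ homeomorphism types.
\end{enumerate}
\end{theorem}

The doubly exponential growth is not caused by the labelling of the objects. It occurs already for a single semi-algebraic set.

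\begin{theorem}\label{the:single}
In each statement below, $c>0$ depends only on the dimensions, $s$ is any sufficiently large integer, and $S$ is a compact set defined by a quantifier-free formula of length $O(s^2)$ involving at most $s$ polynomials.
\begin{enumerate}
\item For $k_1\ge3$ and $k_2\ge1$ there is such an $S\subset\R^{k_1+k_2}$, with degrees at most $k_1$, whose fibers $S_z$ have at least $c\cdot s^{g(k_1-1)k_2}$ homeomorphism types.
\item For $d\ge4$ there is such an $S\subset\R^d$, with degrees at most $d$, such that every simplicial complex homeomorphic to $S$ has at least $c\cdot s^{g(d-2)}$ vertices.
\end{enumerate}
\end{theorem}

\begin{remark}
Our results concern the dependence on $n$. We do not estimate $C(T)$, and we do not claim that the homeomorphisms in Theorem \ref{the:homeo} are definable.
\end{remark}

\section{Background}

This section places the results above among the earlier ones and records which ideas we borrow.

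\subsection{Homotopy types of fibers}
Basu and Vorobjov \cite{BV} considered a semi-algebraic subset of $\R^{k_1+k_2}$ defined by $s$ polynomials of degree at most $D$. They bounded the number of homotopy types of its fibers by $s^{2(k_1+1)k_2}(2^{k_1}k_2D)^{O(k_1k_2)}$. Working in the o-minimal framework of \cite{Basu10}, Basu then proved the following, of which we know no later improvement.

\begin{theorem}[\cite{Basu08}]\label{the:basu}
If $T$ is closed and bounded, the arrangements $\A_z$ have at most $C(T)\cdot n^{(k_1+1)k_2}$ stable homotopy types and at most $C(T)\cdot n^{(k_1+3)k_2}$ homotopy types.
\end{theorem}

Corollary \ref{cor:boolean} also appears in \cite{Basu08}, with the exponent $(k_1+3)k_2$.

\begin{remark}
Theorem \ref{the:basu} is proved by comparing truncated homotopy co-limits, and the two extra units in the exponent are lost in that comparison. We do not use it. Our proof of Theorem \ref{the:homotopy} follows the plan of \cite{BV}: perturb to general position and apply Thom's isotopy lemma. A theorem of van den Dries and Miller on smooth defining functions makes this plan available in every o-minimal structure.
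\end{remark}

\subsection{Homeomorphism types and triangulations}
The earlier upper bounds on homeomorphism types come from cylindrical decomposition \cite{Basu10} and are doubly exponential in both $k_1$ and $k_2$. A singly exponential bound is conjectured in the introduction of \cite{BV} for the fibers of one set, and in the introduction of \cite{Basu08} for arrangements. Theorems \ref{the:single}(1) and \ref{the:lower}(2) refute these conjectures. Theorem \ref{the:homeo} shows that the exponent of $n$ is nevertheless linear in $k_2$.

Cylindrical decomposition also gives triangulations of size $(sD)^{2^{O(d)}}$ in $\R^d$, and it has been a well-known question whether singly exponential size is possible (see \cite{Survey} for the algorithmic context). By Theorem \ref{the:single}(2) there is no bound of the form $(sD)^{d^{O(1)}}$. This does not conflict with the singly exponential decomposition of \cite{CEGS}, which is not a cell complex.

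\begin{remark}
Davenport and Heintz \cite{DH} proved doubly exponential lower bounds for quantifier elimination and cylindrical decomposition. Our examples share with theirs the pattern of raising the complexity to a power at the cost of a few more variables. Their tool is alternation of quantifiers. Ours is alternation of intersection and closure, and these operations commute with every homeomorphism.
\end{remark}

\section{A Stratification Theorem for Arrangements}

The topological input to Theorem \ref{the:homeo} is a Whitney stratification in which each stratum is locally determined by few objects. We construct it in this section.

\subsection{Preliminaries}
Throughout, \emph{smooth} means $C^3$, and the empty set has infinite codimension. We use the following standard facts \cite{Dries,DM}. Definable sets have smooth cell decompositions. The frontier $\cl(X)\setminus X$ of a non-empty definable set has smaller dimension than $X$. The points at which $X$ has local dimension at most $e$ form a relatively open subset of dimension at most $e$. The critical values of a smooth definable map have smaller dimension than its target (Sard's theorem). Closure, local dimension, smoothness and critical values are first-order notions, so applying them to the members of a definable family gives definable families.

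A pair $(N',N)$ of smooth submanifolds of $\R^d$ satisfies \emph{Whitney's condition (b)} at $x\in N$ if the following holds. Whenever distinct points $p_\nu\in N'$ and $q_\nu\in N$ tend to $x$, and the lines $p_\nu q_\nu$ and the tangent spaces of $N'$ at $p_\nu$ converge, the limit line lies in the limit space. This condition survives when $N$ is replaced by a submanifold through $x$, and it always holds if $N'=N$. For disjoint definable $N',N$, the points of $N$ where it fails form a set of dimension less than $\dim N$ \cite{DM,Loi}.

\begin{lemma}\label{lem:filtration}
For every definable family $X=(X_y)$ of subsets of $\R^d$ there are definable families of closed sets
\[
\R^d=X^0_y\supset X^1_y\supset\dots\supset X^{d+1}_y=\emptyset
\]
with these properties. Each $X^j_y\setminus X^{j+1}_y$ is empty or a smooth manifold of codimension $j$, and membership in $X_y$ is locally constant on it. For $i<j$ the pair $(X^i_y\setminus X^{i+1}_y,\,X^j_y\setminus X^{j+1}_y)$ satisfies (b).
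\end{lemma}

\begin{proof}
Suppose $X^0,\dots,X^j$ have been constructed, with $\codim X^j_y\ge j$. Take a smooth cell decomposition compatible with the total spaces of $X$ and $X^j$, with the parameter coordinates first. It decomposes each $X^j_y$ into smooth cells. Let $X^{j+1}_y$ be the closure of the union of the following sets: the cells of codimension greater than $j$, the frontiers of the cells of codimension $j$, and the points of the latter cells $N$ at which $(X^i_y\setminus X^{i+1}_y,N)$ fails (b) for some $i<j$. Then $\codim X^{j+1}_y>j$. Near any point of $X^j_y\setminus X^{j+1}_y$, the set $X^j_y$ coincides with a single cell.
\end{proof}

We fix such a filtration for each family $X$. If $\codim X_y\ge c$, then $X_y\subset X^c_y$, and so
\begin{equation}\label{eq:top}
X_y\text{ coincides with }X^c_y\setminus X^{c+1}_y\text{ near each point of }X_y\setminus X_y^{c+1}.
\end{equation}

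Fix $d$ and $\ell$. A \emph{family with $r$ blocks} is a definable family of subsets $X_y\subset\R^d$ indexed by $y\in(\R^\ell)^r$. For a finite non-empty set $\Sigma\subset\R^\ell$, its \emph{$\Sigma$-instances} are the sets $X_y$ with $y\in\Sigma^r$. Adding dummy blocks does not change the instances, and we do so without comment.

\begin{theorem}\label{the:strat}
Let $T\subset\R^{d+\ell}$ be definable and $1\le m\le d$. There are finite lists $\X_1,\dots,\X_m$, where each member of $\X_c$ is a family with $g(c)$ blocks of closed sets of codimension at least $c$, with the following property. Given a finite non-empty $\Sigma\subset\R^\ell$, let $F_0=\R^d$, and for $c\ge1$ let $F_c$ be the union of all $\Sigma$-instances of members of $\X_c\cup\dots\cup\X_m$. Put $S_c=F_c\setminus F_{c+1}$ for $0\le c<m$. Then:
\begin{enumerate}
\item $S_c$ is empty or a smooth manifold of codimension $c$, and for $c\ge1$ it coincides near each of its points with a $\Sigma$-instance of a member of $\X_c$;
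\item $(S_b,S_c)$ satisfies (b) whenever $b<c$;
\item for every $y\in\Sigma$, membership in $T_y$ is locally constant on $S_c$.
\end{enumerate}
\end{theorem}

\subsection{Generic Points and an Identity Principle}
If one analytic manifold germ meets another in a set of full dimension in the first, then it is contained in the second. Smooth definable manifolds do not have this property. We show that they have it at generic points.

Regard the o-minimal structure as a first-order structure with a predicate for each definable set. Let $\M$ be a $\kappa$-saturated elementary extension, with $\kappa$ larger than the size of the language. We identify definable sets over $\R$ with $\emptyset$-definable sets over $\M$. The facts recalled above, and the inverse function and constant rank theorems for definable maps, hold in $\M$ by transfer.

For finite tuples $a,b$ from $\M$, let $\dim(a/b)$ be the least dimension of a $b$-definable set containing $a$. We omit $b$ if it is empty. The tuple $a$ is \emph{independent} if $\dim(a)$ is its length. This dimension is the rank function of the pregeometry of definable closure \cite{Pillay}. In particular $\dim(a,b)=\dim(a/b)+\dim(b)$. We need three standard facts.

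\begin{itemize}
\item[(G1)] All $b$-definable sets of dimension $\dim(a/b)$ containing $a$ have the same germ at $a$, denoted by $L(a/b)$. It is a smooth manifold germ of that dimension, and it lies in every $b$-definable set containing $a$.
\item[(G2)] A $\emptyset$-definable map $\phi$ defined at $a$ induces a smooth submersion $L(a)\to L(\phi(a))$.
\item[(G3)] For any $b$, every non-empty open box in $\M^e$ contains a point $a$ with $\dim(a/b)=e$.
\end{itemize}
For (G1), let $X,X'$ be $b$-definable sets containing $a$, with $\dim X=\dim(a/b)$. The frontier of $X\setminus X'$ is too small to contain $a$, so $X\subset X'$ near $a$. Moreover $X$ can be taken to be a smooth cell. Fact (G2) follows from Sard's theorem, and (G3) from saturation. By (G1), a $\emptyset$-definable property of an independent tuple holds in a neighborhood of that tuple. The dimension of a germ means its local dimension.

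\begin{lemma}[identity principle]\label{lem:identity}
Let $x,u,v$ be finite tuples from $\M$. If $\dim\bigl(L(x/u)\cap L(x/v)\bigr)=\dim L(x/u)$, then $L(x/u)\subset L(x/v)$.
\end{lemma}

\begin{proof}
Replacing $u$ by a maximal independent subtuple, we may assume that $u$ is independent. Choose maximal subtuples $s$ of $x$ and $w$ of $v$ such that $(s,u)$ and $(u,w)$ are independent. Then $x=\psi(s,u)$ and $v=\chi(u,w)$ for $\emptyset$-definable maps $\psi,\chi$ that are smooth near these points, and $\psi(\cdot,u)$ parametrizes $L(x/u)$ as a graph over the $s$-coordinates. The map
\[
\phi(s',u',w')=\bigl(\psi(s',u'),\chi(u',w')\bigr)
\]
is smooth on an open box $S\times U\times W$ around $p=(s,u,w)$. The tuple $p$ need not be independent. Let $\rho=\dim(x,v)$. Choose a $\emptyset$-definable set $P\ni(x,v)$ with $\dim P=\rho$ and $\dim P_v=\dim(x/v)$. We claim that $d\phi$ has rank at most $\rho$ near $p$.

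Let $\mu(s',u')$ be the vector of all monomials of degree at most $\rho+1$ in the first partial derivatives of $\psi$. Each minor of $d\phi$ of order $\rho+1$ is a scalar product
\[
\lambda(u',w')\cdot\mu(s',u'),
\]
where the entries of $\lambda$ are polynomials in the derivatives of $\chi$. Let $V(s',u')$ be the linear space of vectors $\xi$ such that $\xi\cdot\mu(\cdot,u')$ vanishes in a neighborhood of $s'$. These spaces form a $\emptyset$-definable family. Since $(s,u)$ is independent, we may shrink the box so that $\dim V$ is constant on $S\times U$. A basis of $V(s',u')$ lies in $V(s'',u')$ for all $s''$ near $s'$. Hence $V(\cdot,u')$ is locally constant on $S$. Being definable, it is constant on $S$, for each $u'\in U$.

By hypothesis, the set of $s'\in S$ with $\phi(s',u,w)\in P$ has non-empty interior. By (G3) it contains a point $s^*$ such that $(s^*,u,w)$ is independent. Then $\phi$ maps a whole neighborhood of $(s^*,u,w)$ into $P$, so the minors of order $\rho+1$ vanish there. Thus for all $(u',w')$ near $(u,w)$ and all $s'\in S$,
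\[
\lambda(u',w')\in V(s^*,u')=V(s',u').
\]
So the minors vanish near $p$, which proves the claim.

By (G2), $\phi$ maps $L(p)$ submersively onto $L(x,v)$. Therefore $d\phi$ has rank exactly $\rho$ near $p$, and $\phi$ maps a neighborhood of $p$ into a manifold of dimension $\rho$. The germ of this manifold contains $L(x,v)$, and so equals it. It follows that $\psi(s',u)\in P_v$ for all $s'$ near $s$. Since the germ of $P_v$ at $x$ is $L(x/v)$, the lemma is proved.
\end{proof}

\subsection{Templates}
Let $x\in\M^d$ and let $\Sigma\subset\M^\ell$ be finite and non-empty. For $I\subset\Sigma$ write $L_I=L(x/I)$ and $c_I=\codim L_I$. Call $I$ \emph{primitive} if
\[
c_I\ge1\quad\text{and}\quad\#I\le g(c_I-1).
\]
For $c\ge0$, let $Y_c(x,\Sigma)$ be the intersection of the germs $L_I$ over all primitive $I\subset\Sigma$ with $\#I\le g(c)$. If there is no such $I$, it is the germ of $\M^d$. This germ can only shrink when $c$ or $\Sigma$ grows.

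\begin{definition}[template]
A family $X$ is \emph{$c$-absorbing} if $Y_c(x,\Sigma)\subset X_y$ for every finite non-empty $\Sigma\subset\M^\ell$, every $\Sigma$-instance $X_y$, and every $x\in X_y$. For $c\ge1$, a \emph{template of level $c$} is a $c$-absorbing family with $g(c)$ blocks of closed sets of codimension at least $c$.
\end{definition}

All families here are defined over $\R$. A $c$-absorbing family is $c'$-absorbing for every $c'\ge c$.

\begin{lemma}\label{lem:basic}
Let $c\ge0$.
\begin{enumerate}
\item A family with at most $g(c)$ blocks of closed sets of codimension at least $c+1$ is $c$-absorbing. In particular it is a template of level $c+1$.
\item If $I\subset\Sigma$, $\#I\le g(c)$ and $c_I\ge c+1$, then $L_I$ is the germ at $x$ of a $\Sigma$-instance of such a family.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $x\in X_y$ and let $I$ be the set of entries of $y$. Then $c_I\ge c+1$ and $\#I\le g(c)\le g(c_I-1)$. So $I$ is primitive, and $Y_c(x,\Sigma)\subset L_I\subset X_y$.

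(2) Represent $L_I$ by an $I$-definable set of codimension $c_I$ and let its parameters vary. Replace each member of the resulting family by its closure, or by $\emptyset$ if its codimension is at most $c$. By (G1) the germ at $x$ is unchanged.
\end{proof}

The next lemma is where the function $g$ arises.

\begin{lemma}\label{lem:dichotomy}
If $x$ lies in no $\Sigma$-instance of a template of level $c+1$, then $Y_c(x,\Sigma)$ is a smooth manifold germ of codimension at most $c$.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the set of primitive $I\subset\Sigma$ with $\#I\le g(c)$. We may assume $\mathcal P\ne\emptyset$. Put $a=\max_{I\in\mathcal P}c_I$. By Lemma \ref{lem:basic} we have $a\le c$. Every $I\in\mathcal P$ has at most $g(a-1)$ elements.

Choose $I_0\in\mathcal P$ with $c_{I_0}=a$. Then choose $I_1,I_2,\ldots\in\mathcal P$ so that the germs
\[
M_s=L_{I_0}\cap\dots\cap L_{I_s}
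\]
have strictly decreasing dimensions. Stop when $a+s=c+1$ or when no further choice is possible. For the final value of $s$, using \eqref{eq:g},
\begin{equation}\label{eq:budget}
\codim M_s\ge a+s,\qquad (s+1)\,g(a-1)\le g(a+s).
\end{equation}

Suppose first that $a+s=c+1$. Apply Lemma \ref{lem:basic} to $I_j$, with $c_{I_j}-1$ in place of $c$. It shows that $L_{I_j}$ is the germ of a $\Sigma$-instance of a $(c+1)$-absorbing family of closed sets with at most $g(a-1)$ blocks. Intersect these $s+1$ families, giving each its own blocks. The result is a $(c+1)$-absorbing family $Q$ with at most $g(c+1)$ blocks. Let $Q^\circ_y$ be the relatively open part of $Q_y$ where the local codimension is at least $c+1$, and put $X_y=\cl(Q^\circ_y)$. The family $Q^\circ$ is $(c+1)$-absorbing, because it has the same germs as $Q$ at its own points. The sets $\cl(X_y\setminus Q^\circ_y)$ have codimension at least $c+2$, so they form a $(c+1)$-absorbing family by Lemma \ref{lem:basic}(1). As $X$ is the union of these two families, it is a template of level $c+1$. By \eqref{eq:budget} one of its $\Sigma$-instances contains $x$, contrary to the hypothesis.

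Hence $a+s\le c$. Let $J=I_0\cup\dots\cup I_s$. Then $\#J\le g(a+s)\le g(c)$ and $L_J\subset M_s$. If $c_J>a+s$, then $J\in\mathcal P$, which contradicts the choice of $a$. So $c_J=\codim M_s=a+s$. The germ $M_s$ is represented by a $J$-definable set. Deleting the points where this set has local dimension greater than $\dim M_s$ does not change its germ at $x$, and so (G1) gives $M_s=L_J$.

Since the process could not be continued, $\dim(L_J\cap L_I)=\dim L_J$ for every $I\in\mathcal P$. By Lemma \ref{lem:identity}, $L_J\subset L_I$ for all these $I$. Thus $Y_c(x,\Sigma)=L_J$.
\end{proof}

We can now return to the real numbers.

\begin{lemma}\label{lem:cover}
Let $X$ be a template of level $c$ and $X'$ a template of level at most $c$. There are finitely many templates of level $c+1$ with the following property. Let $\Sigma\subset\R^\ell$ be finite, let $X_y$ and $X'_{y'}$ be $\Sigma$-instances, and let $x\in X_y\cap X'_{y'}$. If the germ of $X_y$ at $x$ is not contained in $X'_{y'}$, then $x$ lies in a $\Sigma$-instance of one of these templates.
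\end{lemma}

\begin{proof}
It suffices to treat the case where $\Sigma$ is the set of entries of $y$ and $y'$. Let $E$ be the $\emptyset$-definable set of triples $(x,y,y')$ over $\M$ such that $x\in X_y\cap X'_{y'}$ and the germ of $X_y$ at $x$ is not contained in $X'_{y'}$.

Let $(x,y,y')\in E$, and suppose that $x$ lies in no $\Sigma$-instance of any template of level $c+1$. Let $I$ be the set of entries of $y$. Then $c_I\ge c$, and Lemma \ref{lem:basic} excludes $c_I>c$. So the germ of $X_y$ is $L_I$, a manifold germ of codimension $c$. By Lemma \ref{lem:dichotomy}, $Y_c(x,\Sigma)$ is a manifold germ of codimension at most $c$. It lies in both $X_y$ and $X'_{y'}$, since both families are $c$-absorbing. Hence it equals the germ of $X_y$, and that germ lies in $X'_{y'}$. This is a contradiction.

Thus $E$ is covered by the $\emptyset$-definable conditions $x\in Z_{y''}$, where $Z$ is a template of level $c+1$ and $y''$ is a selection of entries of $(y,y')$. By saturation finitely many of these conditions cover $E$. In particular they cover its real points.
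\end{proof}

\subsection{Proof of Theorem \ref{the:strat}}
Start with $\X_0=\{T\}$, viewed as a family with one block, and with the other lists empty. For $c=0,\dots,m-1$ in turn, do the following.
\begin{itemize}
\item For $X\in\X_c$ and $c<j\le m$, add to $\X_j$ the family $X^j$ of Lemma \ref{lem:filtration}. It is a template of level $j$ by Lemma \ref{lem:basic}(1).
\item If $c\ge1$, add to $\X_{c+1}$ the templates given by Lemma \ref{lem:cover} for all $X\in\X_c$ and $X'\in\X_1\cup\dots\cup\X_c$.
\end{itemize}
The lists are finite and depend only on $T$ and $m$. Fix $\Sigma$. In what follows, an instance is a $\Sigma$-instance.

Let $1\le c<m$ and $x\in S_c$. Then $x$ lies in an instance $X_y$ with $X\in\X_c$. Since $x\notin F_{c+1}$, Lemma \ref{lem:cover} shows that all instances of members of $\X_c$ through $x$ have the same germ. The instances are closed and finite in number, so this is the germ of $S_c$. As $X^{c+1}_y\subset F_{c+1}$, assertion (1) follows from \eqref{eq:top}. Lemma \ref{lem:cover} also gives:
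\begin{itemize}
\item[($*$)] the germ of $S_c$ at $x$ lies in every instance through $x$ of a member of $\X_1\cup\dots\cup\X_c$.
\end{itemize}

For (3), let $y\in\Sigma$ and $x\in S_c$, with $0\le c<m$. Since $T^{c+1}_y\subset F_{c+1}$, we have $x\in T^j_y\setminus T^{j+1}_y$ for some $j\le c$. The germ of $S_c$ lies in $T^j_y\setminus T^{j+1}_y$, trivially if $j=0$ and by ($*$) otherwise. Now apply Lemma \ref{lem:filtration}.

For (2) we may assume $b\ge1$. Let $p_\nu\in S_b$ and $q_\nu\in S_c$ tend to $x\in S_c$. After passing to a subsequence, all $p_\nu$ lie in one instance $X_y$ with $X\in\X_b$. By the above and \eqref{eq:top}, $S_b$ coincides with $X^b_y\setminus X^{b+1}_y$ near each $p_\nu$. Since $X_y$ is closed, $x\in X_y$. Hence $x\in X^j_y\setminus X^{j+1}_y$ for some $j$ with $b\le j\le c$. Apply ($*$) to $X^j_y$ if $j>b$, and to $X_y\subset X^b_y$ if $j=b$. In both cases $q_\nu\in X^j_y\setminus X^{j+1}_y$ for large $\nu$. Condition (b) for these sequences now follows from Lemma \ref{lem:filtration} if $j>b$, and from smoothness if $j=b$. \qed

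\section{Proofs of the Main Theorems}

In this section $k=k_1$ and $q=k_2$ unless stated otherwise. In the upper bounds, implied constants depend only on $T$.

\subsection{Summary of the main ideas}
For each upper bound we find a closed set in $\R^q$ off which Thom's isotopy lemma applies, and we count the components of its complement. For homotopy types we may first thicken the objects into general position. The closed set then consists of $O(n^{k+1})$ pieces from fixed families. For homeomorphism types no perturbation is allowed. Here Theorem \ref{the:strat} provides $O(n^{g(k+1)})$ pieces, and the parameters lying on the pieces are handled by induction on $q$.

The lower bound uses the degeneracies that perturbation destroys. The hypersurfaces $u+tf(w)=0$ and $-u+tf'(w)=0$ both contain $W=\{u=t=0\}$. The rest of their intersection accumulates on $W$ exactly along $\{f+f'=0\}$. Thus $N$ hypersurfaces of each kind determine $N^2$ hypersurfaces of $W$ in a topologically invariant way. In codimension $r$ one obtains $N^r$ hypersurfaces, and the construction can be repeated inside $W$. Codimensions add while exponents multiply.

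\subsection{Tools from Tame Topology}
We use the following known results.
\begin{itemize}
\item[(T1)] \emph{Hardt triviality} \cite{Coste,Dries}. The target of a continuous definable map has a finite definable partition such that the map is definably a product over each part, compatibly with finitely many given definable subsets.
\item[(T2)] \emph{Zero sets} \cite[4.22]{DM}. Every closed definable subset of $\R^e$ is the zero set of a smooth definable function on $\R^e$.
\item[(T3)] \emph{Sublevel sets.} If $\varphi:\R^k\to[0,\infty)$ is continuous, proper and definable, then $\{\varphi=0\}$ is a deformation retract of $\{\varphi\le t\}$ for all small $t>0$. This follows from the triangulation of definable functions \cite{Coste}.
\item[(T4)] \emph{Thom's first isotopy lemma} \cite{Mather}. Let $U\subset\R^q$ be open. Let a closed subset $Z$ of $\R^k\times U$ be partitioned into finitely many connected smooth manifolds satisfying (b). Suppose $\pi:Z\to U$ is proper and is a submersion on each stratum. Then the fibers over any two points of a component of $U$ are related by a homeomorphism preserving every stratum.
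\end{itemize}

The counting argument below is that of \cite{Basu10,BV}.

\begin{lemma}\label{lem:count}
Fix finitely many definable families of closed subsets of $\R^q$. The complement of a union of $N\ge1$ of their members has $O(N^q)$ connected components.
\end{lemma}

\begin{proof}
Add the point at infinity to each member, obtaining compact definable subsets $D_1,\dots,D_N$ of the $q$-sphere. By Alexander duality and the Mayer--Vietoris inequality, the number of components is at most
\[
1+b_{q-1}\Bigl(\bigcup_iD_i\Bigr)\le1+\sum_{1\le\#J\le q}b_{q-\#J}\Bigl(\bigcap_{i\in J}D_i\Bigr).
\]
By (T1) the summands are uniformly bounded.
\end{proof}

We also need a standard fact about diagrams of complexes.

\begin{lemma}\label{lem:diagram}
Let $A_i\subset B_i$, $i\in[n]$, be compact definable sets. Suppose that $\bigcap_{i\in I}A_i\hookrightarrow\bigcap_{i\in I}B_i$ is a homotopy equivalence for every non-empty $I\subset[n]$. Then the arrangements $\{A_i\}$ and $\{B_i\}$ are homotopy equivalent.
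\end{lemma}

\begin{proof}
Triangulate all the sets simultaneously. Let $K$ be a finite CW-complex covered by subcomplexes $K_i$, and let $K'$ be a subcomplex. Let $F:K\to\bigcup B_i$ satisfy $F(K_i)\subset B_i$ and $F(K_i\cap K')\subset A_i$. We claim that $F$ is homotopic relative to $K'$, through maps sending each $K_i$ into $B_i$, to a map sending each $K_i$ into $A_i$.

Construct the homotopy cell by cell. For a cell $e$ outside $K'$, let $I=\{i\mid e\subset K_i\}$. On the bottom and sides of the cylinder over $e$ the homotopy is already defined. There it is a map of a disc into $\bigcap_IB_i$ whose boundary goes into $\bigcap_IA_i$. By hypothesis this disc can be deformed into $\bigcap_IA_i$ with its boundary fixed, which fills in the cylinder.

Apply the claim to the identity of $\bigcup B_i$, with $K'=\emptyset$. We obtain a diagram preserving map $G:\bigcup B_i\to\bigcup A_i$ and a diagram preserving homotopy $H$ from the identity to $G$. Then apply the claim to the restriction of $H$ to $(\bigcup A_i)\times[0,1]$, relative to both ends. This shows that $G$ is a two-sided homotopy inverse of the inclusion.
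\end{proof}

\subsection{The Upper Bound for Homotopy Types}

\begin{proof}[Proof of Theorem \ref{the:homotopy}]
Let $A_i=T_{y_i}$, and let $Z\subset\R^q$ be a finite set such that the $\A_z$, $z\in Z$, are pairwise not homotopy equivalent. We must bound $\#Z$.

By (T1) applied to $x\mapsto|x|$, there is $R>0$ such that each $\A_z$, $z\in Z$, has a diagram preserving deformation retraction onto its intersection with the ball $|x|\le R$. By (T2) write $T=\{f=0\}$, and put
\[
f_i(x,z)=f(x,z,y_i)^2+\max(0,|x|^2-R^2)^4.
\]
For $\eps\in\R_{>0}^n$, let $\A^\eps_z$ be the arrangement of the compact sets $\{x\mid f_i(x,z)\le\eps_i\}$. These sets are bounded uniformly in $z$.

For $I\subset[n]$ with $1\le\#I\le k+1$, let $D_I(\eps)$ be the set of $z$ such that $(\eps_i)_{i\in I}$ is a critical value of $x\mapsto(f_i(x,z))_{i\in I}$. When $\#I=k+1$, every value attained is critical. The sets $D_I(\eps)$ are closed, by the uniform boundedness. They belong to $k+1$ definable families depending only on $f$, with parameters $R$ and $(y_i,\eps_i)_{i\in I}$. By Lemma \ref{lem:count}, the complement $U(\eps)$ of their union has $O(n^{(k+1)q})$ components.

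A linearly dependent family in $\R^k$ has a dependent subfamily of size at most $k+1$. Hence, at every point of $\R^k\times U(\eps)$, the gradients $\nabla_xf_i$ of the functions with $f_i=\eps_i$ are independent. These functions, together with $z$, are part of a local coordinate system. So the components of the sign conditions on the $f_i-\eps_i$ satisfy (b), and $\pi$ is a submersion on each of them. Also $\pi$ is proper on $\bigcup_i\{f_i\le\eps_i\}$. By (T4), the homeomorphism type of $\A^\eps_z$ is constant on each component of $U(\eps)$.

It remains to choose $\eps$. By Sard's theorem, the set of $\eps$ with $Z\not\subset U(\eps)$ has dimension less than $n$. So there is $v\in\R^n_{>0}$ such that $Z\subset U(tv)$ for almost all $t>0$. For $z\in Z$ and non-empty $I\subset[n]$, apply (T3) to $\varphi=\max_{i\in I}f_i(\cdot,z)/v_i$. Together with Lemma \ref{lem:diagram}, this shows that for all small $t$ and all $z\in Z$ the arrangement $\A^{tv}_z$ is homotopy equivalent to $\A_z$. For a suitable $t$, the points of $Z$ therefore lie in distinct components of $U(tv)$.
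\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:boolean}]
We use the same reduction as \cite{Basu08}. With $f$ as above, $S$ is a union of sign conditions on the functions $h_i=f(\cdot,\cdot,y_i)^2$. In each of these sign conditions replace $h_i=0$ by $h_i\le\eps$ and $h_i>0$ by $h_i\ge\delta$, and add the condition $|x|^2\le1/\delta$. Call the resulting set $S(\delta,\eps)$. The main theorem of Gabrielov and Vorobjov \cite{GV}, in its constructible case, states that for fixed $z$ and $0<\eps_0\ll\delta_0\ll\dots\ll\eps_k\ll\delta_k\ll1$ the set $\bigcup_{j=0}^kS(\delta_j,\eps_j)_z$ is homotopy equivalent to $S_z$.

The same $\eps_j,\delta_j$ can be used for any finite set of values of $z$. The union is then given by one negation-free formula in $(k+1)(2n+1)$ sets, all of which are fibers of a closed definable set depending only on $T$. A homotopy equivalence of arrangements restricts to a homotopy equivalence of the sets given by such a formula. Now apply Theorem \ref{the:homotopy}.
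\end{proof}

\subsection{The Upper Bound for Homeomorphism Types}

\begin{proof}[Proof of Theorem \ref{the:homeo}]
Put $\gamma=g(k+1)$. We use induction on $q$, for all $T$ at once. For $q=0$ there is only one arrangement, so let $q\ge1$.

Identify $\R^k$ with its open unit ball $B$ by a semi-algebraic homeomorphism. Using one more parameter, enlarge the family $T$ so that $B\times\R^q$ and $\cl(B)\times\R^q$ are members. Let $\Sigma$ consist of the parameters of these two sets and of $A_1,\dots,A_n$. Apply Theorem \ref{the:strat} with $d=k+q$ and $m=k+1$.

For $X\in\X_{k+1}$ let $D^X_y=\cl(\pi(X_y))$. For $X\in\X_c$ with $1\le c\le k$, consider the points at which $X_y$ is a smooth manifold of codimension $c$, and let $D^X_y$ be the closure of the set of critical values of $\pi$ on this manifold. These are finitely many definable families of closed subsets of $\R^q$ of dimension less than $q$. They have $O(n^\gamma)$ members with parameters from $\Sigma$. Let $U$ be the complement of the union of these members.

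The set $\R^k\times U$ does not meet $F_{k+1}$. The components of its intersections with $S_0,\dots,S_k$ satisfy (b), and $\pi$ is a submersion on each of them. Over $U$, each of the sets $A_i$, $B\times\R^q$ and $\cl(B)\times\R^q$ is a union of these strata. Apply (T4) to $\cl(B)\times U$ and restrict the resulting homeomorphisms to $B$. The ambient homeomorphism type of $\A_z$ is thus constant on each component of $U$. By Lemma \ref{lem:count}, the points of $U$ contribute $O(n^{\gamma q})$ types.

By cell decomposition, there are finitely many definable families of maps $\phi_j(\cdot,y):\R^{q-1}\to\R^q$, not necessarily continuous and depending only on $T$, whose images cover $D^X_y$ for every $y$. Put
\[
T^{(j)}=\{(x,z',y',y)\mid(x,\phi_j(z',y),y')\in T\}.
\]
For fixed $y$, the arrangements $\A_{\phi_j(z',y)}$, $z'\in\R^{q-1}$, are the fibers of the $T^{(j)}$-arrangement with parameters $(y_i,y)$, $i\in[n]$. Here we use the original coordinates on $\R^k$. By induction they have $O(n^{\gamma(q-1)})$ types, uniformly in $y$. So the complement of $U$ contributes $O(n^\gamma\cdot n^{\gamma(q-1)})$ types.
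\end{proof}

\subsection{The Lower Bounds}
Fix a decomposition $k+1=r_1+\dots+r_h$ with all $r_j\ge2$, and now let $\gamma=r_1\cdots r_h$. Both $\gamma=k+1$ (with $h=1$) and $\gamma=g(k+1)$ arise in this way. Write the points of $\R^k$ as
\[
x=(u^1,t_1,\dots,u^{h-1},t_{h-1},u^h),\qquad t_j\in\R,\quad u^j\in\R^{r_j},\quad\sum_{a=1}^{r_j}u^j_a=0.
\]
The dimension is indeed $\sum_j(r_j-1)+h-1=k$. Let $K$ be the polytope given by $|u^j_a|\le1$ and $0\le t_j\le1$. For $0\le j<h$ put
\[
W_j=\{x\in K\mid u^i=0,\ t_i=0\text{ for }i\le j\},\qquad\Lambda_j=[r_{j+1}]\times\dots\times[r_h].
\]
For $\beta\in\Lambda_j$ define polynomials $P^j_\beta(x,\theta)$ by descending induction on $j$:
\[
P^{h-1}_a=u^h_a+\theta,\qquad P^{j-1}_{(a,\beta)}=u^j_a+t_jP^j_\beta\quad(1\le j<h).
\]
The polynomial $P^j_\beta$ has degree at most $h$, is affine in $\theta$, and does not involve $u^i$ or $t_i$ for $i\le j$. Let
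\[
H^j_\beta(\theta)=\{x\in W_j\mid P^j_\beta(x,\theta)=0\}.
\]

\begin{lemma}\label{lem:average}
Let $1\le j<h$ and $\beta\in\Lambda_j$. Let $\bar\theta$ be the mean of real numbers $\theta_1,\dots,\theta_{r_j}$. Then
\[
W_j\cap\cl\Bigl(\Bigl(\,\bigcap_{a=1}^{r_j}H^{j-1}_{(a,\beta)}(\theta_a)\Bigr)\setminus W_j\Bigr)=H^j_\beta(\bar\theta).
\]
If the $\theta_a$ are continuous functions of $z\in[0,1]^q$, the same identity holds for the corresponding subsets of $K\times[0,1]^q$.
\end{lemma}

\begin{proof}
A point $x\in W_{j-1}$ lies in the intersection exactly when $u^j_a=-t_jP^j_\beta(x,\theta_a)$ for all $a$. If $t_j=0$, this forces $x\in W_j$. If $t_j>0$, summing over $a$ gives $P^j_\beta(x,\bar\theta)=0$, and this equation persists in the closure. So the left side is contained in the right side.

Conversely, let $x\in H^j_\beta(\bar\theta)$. Change $t_j$ to a small $\tau>0$ and each $u^j_a$ to $-\tau P^j_\beta(x,\theta_a)$. The new values of the $u^j_a$ have sum zero. We obtain a point of the intersection outside $W_j$, which tends to $x$ as $\tau\to0$. Both arguments apply unchanged in the presence of $z$.
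\end{proof}

For $\theta_1,\dots,\theta_{r_h}\in[-1,1]$, the set $\bigcap_aH^{h-1}_a(\theta_a)$ is one point if $\sum_a\theta_a=0$, and is empty otherwise. Apply Lemma \ref{lem:average} for $j=1,\dots,h-1$ and then take this last intersection. This defines a fixed expression $\Phi$, built from the operations $E\cap E'$ and $\cl(E\setminus E')$, such that for $\theta_\alpha\in[-1,1]$, $\alpha\in\Lambda_0$,
\begin{equation}\label{eq:Phi}
\Phi\bigl((W_j)_j,\,(H^0_\alpha(\theta_\alpha))_\alpha\bigr)=
\begin{cases}
\text{one point}&\text{if }\sum_\alpha\theta_\alpha=0,\\
\emptyset&\text{otherwise.}
\end{cases}
\end{equation}

\begin{proof}[Proof of Theorem \ref{the:lower}]
Enumerate $\Lambda_0$ as $\alpha_1,\dots,\alpha_\gamma$, and let $N\ge2$. Let $\A$ consist of the sets $W_j\times[0,1]^q$, $0\le j<h$, and the sets
\[
A_{p,i,e}=\{(x,z)\in K\times[0,1]^q\mid P^0_{\alpha_i}(x,\,z_p-eN^{-i})=0\}
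\]
for $p\in[q]$, $i\in[\gamma]$ and $e\in\{0,\dots,N-1\}$. All these sets are fibers of one compact semi-algebraic set that does not depend on $N$. Its two parameters are an integer label for $j$ or for $(p,i)$, and a number in $[0,1]$ standing for $eN^{-i}$. There are $h+q\gamma N$ objects. Given $n$, take $N=\lfloor(n-h)/(q\gamma)\rfloor$ and repeat one object to obtain exactly $n$.

For $\sigma=(e_1,\dots,e_\gamma)\in\{0,\dots,N-1\}^\gamma$ put
\[
\zeta(\sigma)=\frac1\gamma\sum_{i=1}^\gamma e_iN^{-i}.
\]
These are $N^\gamma$ distinct numbers in $[0,1]$. For $z\in[0,1]^q$, let $\Phi_{p,\sigma}(z)$ be the result of applying $\Phi$ to the $W_j$ and to the fibers over $z$ of $A_{p,1,e_1},\dots,A_{p,\gamma,e_\gamma}$. By \eqref{eq:Phi},
\[
\Phi_{p,\sigma}(z)\ne\emptyset\iff z_p=\zeta(\sigma).
\]

A homeomorphism from $\A_z$ to $\A_{z'}$ is a homeomorphism of $K=W_0$ carrying each object onto the corresponding one. It therefore carries $\Phi_{p,\sigma}(z)$ onto $\Phi_{p,\sigma}(z')$. Hence the $N^{\gamma q}$ points $z=(\zeta(\sigma_1),\dots,\zeta(\sigma_q))$ give pairwise non-homeomorphic arrangements. Taking $\gamma=g(k+1)$ proves (2).

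If $h=1$, then $\Phi$ is simply an intersection of objects. Homotopy equivalent arrangements have the same non-empty intersections. So in this case the same points give distinct homotopy types, which proves (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{the:single}]
We encode an arrangement in a single set, using two more dimensions. In $\R^2$ let $G_0=[-1,0]^2$. For $i\in[n]$ let $J_i$ be the open segment from the origin to $(1,2i)$, and let
\[
G_i=\bigl([1,i+2]\times[2i,2i+1]\bigr)\setminus\bigcup_{j=2}^{i+1}\bigl(j,j+\tfrac12\bigr)\times\bigl(2i+\tfrac13,2i+\tfrac23\bigr).
\]
All these sets are pairwise disjoint. Each $G_i$ is compact and connected, has local dimension $2$ everywhere, and has first Betti number $i$. Together they are described by $O(n^2)$ sign conditions on $O(n)$ linear polynomials.

For a convex polytope $\Omega$ and closed semi-algebraic subsets $E_1,\dots,E_n$ of $\Omega$, define the compact set
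\[
S(\Omega;E_1,\dots,E_n)=\bigcup_{i=0}^n(\Omega\times G_i)\ \cup\ \bigcup_{i=1}^n(E_i\times J_i).
\]
The sets $E_i\times\{0\}$ can be recovered from its topology alone, as follows. The points of maximal local dimension form $\bigcup_i\Omega\times G_i$. The components $\Omega\times G_i$ of this set are distinguished by their first Betti numbers. For $i\ge1$, the set $E_i\times J_i$ is the union of those components of the remainder whose closures meet $\Omega\times G_i$. Finally,
\[
E_i\times\{0\}=\cl(E_i\times J_i)\cap(\Omega\times G_0).
\]
Consequently a homeomorphism between two such sets induces a homeomorphism of the underlying arrangements. The same description shows that in any triangulation each $E_i\times\{0\}$ is a subcomplex, since every step produces a union of open simplices.

Now take the arrangement $\A$ of the previous proof with $\gamma=g(k+1)$, and let
\[
S=S(K\times[0,1]^q;\A)\subset\R^{k+2}\times\R^q.
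\]
It is defined by a formula of length $O(N^2)$ in $O(N)$ polynomials of degree at most $h\le k$, so we may take $N$ proportional to $s$. Its fiber over $z\in[0,1]^q$ is $S(K;\A_z)$. These fibers have at least $N^{\gamma q}$ homeomorphism types. With $k=k_1-2$ and $q=k_2$ this is (1).

For (2) take $q=1$ and $k=d-3$. In a triangulation of $S$, the copies in $K\times[0,1]\times\{0\}$ of all objects of $\A$ are subcomplexes. The operations in $\Phi$ take subcomplexes to subcomplexes. Apply $\Phi$ to the sets $W_j\times[0,1]$ and $A_{1,i,e_i}$, $i\in[\gamma]$. By the second assertion of Lemma \ref{lem:average}, the result is a single point with $z$-coordinate $\zeta(\sigma)$. This point must be a vertex. As $\sigma$ varies we obtain $N^{g(d-2)}$ distinct vertices.
\end{proof}

\end{document}
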